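\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{informal}{Main Result}
\newtheorem{openq}{Open Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\REV}{\mathsf{Rev}}
\newcommand{\OBJ}{\mathsf{Obj}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\mc}{\mathrm{MC}}
\newcommand{\wsmc}{\mathrm{WSMC}}
\newcommand{\bg}{\mathsf{bg}}
\newcommand{\tp}{\mathsf{top}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PP}{\mathcal{P}}

\title{Efficient Approximation Schemes and Linear-Size Menus\\ for a Buyer with Independent Items}
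\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller offers $n$ items to one buyer whose item values are independent and possibly unbounded. We show that a mechanism earning a $(1-\eps)$ fraction of the optimal revenue can be computed in time $f(\eps)$ times a fixed polynomial. The buyer may be unit-demand, additive, or $k$-demand for any $k$. The best previous scheme, due to Kothari, Mohan, Schvartzman, Singla and Weinberg, takes quasi-polynomial time for a unit-demand buyer, and no subexponential scheme was known for an additive buyer.

For unit-demand and additive buyers the mechanism is a list of only $n+f(\eps)$ options, which resolves an open problem of Babaioff, Gonczarowski and Nisan. We determine the worst-case menu complexity for fixed $\eps$ to be $(1-\eps+o(1))n$. The same formula gives the symmetric menu complexity for every $k$.

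Finally, we show that a subadditive buyer over independent items can require symmetric menu complexity $2^{\Omega(n)}$, already for a $0.99$-approximation.
\end{abstract}

\section{Introduction}

One posted price is an optimal way to sell one item to one buyer~\cite{Mye81}. With several items the optimum may use a continuum of lotteries~\cite{DDT13}, and computing it is intractable even for independent values with constant-size supports~\cite{DDT14,CDOPSY15}. For independent values, simple mechanisms do recover a constant fraction of the optimal revenue~\cite{CHK07,CMS15,BILW14,RW15,JL24}.

This paper asks what it costs to recover all but an $\eps$ fraction. We measure the cost in two ways: by the time needed to find the mechanism, and by the number of options it offers. For fixed $\eps$, we show that the first is polynomial and we find the leading term of the second.

\subsection{Main Result Part 1: Polynomial Computational Complexity}

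A \emph{$k$-demand} buyer values a set at the sum of her $k$ largest item values in it. She is \emph{unit-demand} if $k=1$ and \emph{additive} if $k\ge n$. Kothari, Mohan, Schvartzman, Singla and Weinberg~\cite{KMSSW19} gave a $(1-\eps)$-approximation for a unit-demand buyer with independent values that runs in time $n^{(\log n)^{\poly(1/\eps)}}$. Their Open Question~1 asks for polynomial time in this setting, and for subexponential time when the buyer is additive. We obtain polynomial time in both, with an exponent that does not depend on $\eps$.

\begin{informal}[Informal, see Theorem~\ref{thm:main}]
For every $k$, a $(1-\eps)$-approximately optimal mechanism for a $k$-demand buyer with independent values can be computed in time $f(\eps)\cdot\poly(n)$.
\end{informal}

\subsection{Main Result Part 2: Linear Menu Complexity}

The \emph{menu complexity} of a mechanism is its number of options~\cite{HN13}. For an additive buyer, Babaioff, Gonczarowski and Nisan~\cite{BGN17} proved that $(\log n/\eps)^{O(n)}$ options suffice. Their Open Problem~1.6 asks whether polynomially or quasi-polynomially many suffice for fixed $\eps$. For a unit-demand buyer, \cite{KMSSW19} proved a quasi-polynomial bound on the \emph{symmetric} menu complexity, a smaller quantity that counts options up to permutations of the items.

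\begin{informal}[Informal, see Theorem~\ref{thm:main}]
For unit-demand and additive buyers with independent values, $n+f(\eps)$ options suffice for a $(1-\eps)$-approximation. For every $k$, symmetric menu complexity $n+f(\eps)$ and ordinary menu complexity $n^{f(\eps)}$ suffice.
\end{informal}

For unit-demand and additive buyers the menu has a simple form. The items are grouped into a bounded number of bundles, and the buyer sees a bounded number of lotteries over these bundles. Each item may also be offered alone at one very high price.

\subsection{Approximating Bounded Distributions via Hidden Positions}

The scheme of~\cite{KMSSW19} rounds the marginals until only polylogarithmically many distinct ones remain, and then exploits symmetry. The logarithms arise because probabilities range over $\log n$ scales. We instead give each item a weight and round its marginal \emph{relative to that weight}. This leaves a number of classes that depends only on $\eps$.

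Items in a class are now far from identically distributed, so symmetry is not available. However, \emph{which} items of a class receive high values is independent of \emph{what} those values are. We average the optimal mechanism over these positions and over all low values. The result is an exactly truthful mechanism in bounded dimension, in which the low values contribute an amount that is the same for all types. What remains is to deliver that amount with a small menu.

When $k$ is small, we deliver it by a uniform lottery over many of the buyer's best items. When $k$ is large, we deliver it by handing out whole bundles. The danger here is that a buyer with a high value hidden inside a bundle gets it too cheaply. We plant artificial small values at random positions to show that the original mechanism already gave her this opportunity. This argument covers the additive example that \cite[Section~11]{KMSSW19} identifies as a barrier for earlier methods.

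\subsection{Extensions}

Two lower bounds complement the main results.
\begin{itemize}
\item For every fixed $\eps\in(0,1)$, the worst-case menu complexity of a $(1-\eps)$-approximation is $(1-\eps+o(1))n$ for unit-demand and additive buyers. The same holds for symmetric menu complexity and every $k$ (Theorem~\ref{thm:sharp}).
\item For subadditive buyers over independent items, a $0.99$-approximation can require symmetric menu complexity $2^{\Omega(n)}$ (Theorem~\ref{thm:subadd}). This gives a negative answer to the subadditive menu-complexity part of Open Question~1 of~\cite{KMSSW19}.
\end{itemize}

\subsection{Related Work}

The closest work is~\cite{KMSSW19}. A June 2026 account by Jin and Lu~\cite{JL24} still lists its quasi-polynomial scheme as the only one for optimal lottery pricing, and gives a polynomial-time $3$-approximation. We use three ideas from~\cite{KMSSW19}: rewarding a bounded mechanism for the fraction of each item that it never allocates, measuring coupling error only on the allocations that are bought, and rounding probabilities multiplicatively. The first of these builds on the treatment of high values in~\cite{BGN17}. We prove the versions that we need.

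Approximation schemes are also known for restricted priors~\cite{DW12} and for restricted mechanisms. The latter include item pricings for a unit-demand buyer~\cite{CD11,BGPT25} and partition mechanisms for an additive buyer~\cite{Rub16}. These classes of mechanisms can lose a constant fraction of the optimal revenue. Exact optimization is $\#\mathsf P$-hard for an additive buyer even with i.i.d.\ values~\cite{LLW26}.

Several other ingredients are standard. Discounting prices to repair incentives is usually attributed to Nisan; see~\cite{BBHM05,CHK07}. Symmetrizing a mechanism is from~\cite{DW12}. Separating core from tail is from~\cite{LY13,BILW14}, and splitting revenue according to the favorite item is from~\cite{CMS15,CDW16}. Our averaging lemma is a relative of the marginal mechanism of~\cite{HN17}. Grouping similar items to shorten a menu appears in~\cite{Rub16,BGN17,KMSSW19}.

\subsection{Discussion and Open Problems}

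We settle the dependence on $n$, but not the dependence on $\eps$. Our $f$ is doubly exponential for a unit-demand buyer and triply exponential in general. For the menu complexity of an additive buyer, \cite[Theorem~1.5]{BGN17} forces only $f(\eps)\ge 2^{\Omega(1/\eps)}$.

\begin{openq}
Can one take $f(\eps)=2^{\poly(1/\eps)}$? Is there a fully polynomial scheme that outputs an implicitly described menu?
\end{openq}

\begin{openq}
For fixed $k\ge2$, is the ordinary menu complexity linear in $n$? We prove only a polynomial bound.
\end{openq}

We do not address multiple buyers, or running time for subadditive buyers.

\subsection{Roadmap}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:overview} states the main theorem and derives it from three propositions. Section~\ref{sec:setup} collects tools, and Sections~\ref{sec:reduction}--\ref{sec:large} prove the propositions. Sections~\ref{sec:sharp} and~\ref{sec:subadd} prove the extensions. Appendix~\ref{app:samples} treats distributions given by sample access.

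\section{Preliminaries}\label{sec:prelim}

\subsection{Distributions and Revenue}

Except in Section~\ref{sec:subadd}, the buyer is $k$-demand and her \emph{type} $v\in\mathbb R_+^n$ is drawn from a product distribution $D$. We allow $k>n$. We write $v(S)$ for her value for a set $S$, averaged over $S$ if it is random. We put $V(v):=v([n])$, and $v\wedge y$ denotes $v$ with each coordinate capped at $y$.

An \emph{option} is a pair $(S,p)$ of a random set and a price $p\ge0$. A \emph{menu} $M$ is a set of options that includes the null option $(\emptyset,0)$. The buyer picks an option maximizing $v(S)-p$, and $u_M(v)$ denotes the maximum. Ties go to the higher price, and then follow a fixed order. The expected payment is $\REV_M(D)$, and its supremum over menus is $\REV(D)$. We assume $0<\REV(D)<\infty$. All menus below are finite, which does not change the supremum.\footnote{Given any menu, the types in $[0,R]^n$ account for all but $o(1)$ of its revenue as $R\to\infty$. A finite net of the options they buy leaves each of them regret $o(1)$. By inequality~\eqref{eq:nudge}, this net, slightly discounted, loses only $o(1)$ revenue.} Finally, let
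\[a_i(M):=\max_{(S,p)\in M}\Pr[i\in S].\]

\subsection{Menu Complexity}

The menu complexity $\mc(M)$ is the number of non-null options. An \emph{orbit} is a set $\{(\sigma(S),p):\sigma\in\Sigma\}$, where $\Sigma$ is a group of permutations of the items. The \emph{weak symmetric menu complexity} $\wsmc(M)$ of~\cite{KMSSW19} is the least number of orbits, each with its own group, whose union is the set of non-null options. Thus $\wsmc(M)\le\mc(M)$.

\subsection{Computational Problem}

The input lists each marginal as a finite table of rational values and probabilities, and $|D|$ is its length. The output is a description of a menu from which the buyer's choice can be computed within the stated time bound. Statements about the existence of menus hold for arbitrary marginals.

\section{Overview: From Unbounded Values to Boundedly Many Types}\label{sec:overview}

\begin{theorem}\label{thm:main}
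There is a function $f(\eps)=\exp\exp\exp(O(\eps^{-10}))$ with the following property. For all $n$, $k$, $\eps\in(0,1)$ and every $D$ that is $k$-demand over $n$ independent items, there is a menu $M$ with $\REV_M(D)\ge(1-\eps)\REV(D)$ such that:
\begin{enumerate}
\item $\wsmc(M)\le n+f(\eps)$;
\item $\mc(M)\le n+f(\eps)$ if $k=1$ or $k\ge\min\{n,f(\eps)\}$, and $\mc(M)\le n+f(\eps)n^{f(\eps)}$ in all cases;
\item $M$ can be computed deterministically in time $f(\eps)\cdot\poly(|D|)$.
\end{enumerate}
For $k=1$ one may take $f(\eps)=\exp\exp(O(\eps^{-20}))$.
\end{theorem}

It suffices to achieve a ratio of $1-O(\eps)$ when $1/\eps$ is an integer larger than a suitable absolute constant, and we assume this in the proof. All constants in $O(\cdot)$ are absolute. Set
\[\xi:=\eps^2,\qquad U:=1/\xi,\qquad T:=2^{1/\xi}.\]
We often use that $1/T$ is smaller than any fixed power of $\xi$.

The first part of the proof replaces very high values by a reward for holding items back.

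\begin{defn}[Core instance]
A \emph{core instance} is a product distribution $D$ on $[0,T]^n$ with $\E[V]\le U$, together with weights $\beta_i\ge0$ satisfying $\sum_i\beta_i\le1$. The objective is
\[\OBJ_M(D):=\REV_M(D)+\sum_i\beta_i\,(1-a_i(M)),\]
and $\OPT$ is its supremum over menus. A \emph{solution} is a menu $M$ and a number $\Phi$ such that $\Phi\ge\OPT-O(\xi)$ and $\OBJ_M(D)\ge\Phi-O(\xi)$.
\end{defn}

\begin{proposition}\label{prop:reduction}
From any $D$ one can construct, after rescaling values, $1/\eps$ core instances with the same $n$ and $k$. Given solutions to them and any $\alpha\in(0,1]$, one can add at most $\lceil\alpha n\rceil$ options to one of the menus so that it earns at least $\alpha(1-O(\eps))\REV(D)$ on $D$. Both steps take polynomial time.
\end{proposition}

The second part solves core instances. There are two constructions, one for each end of the range of $k$.

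\begin{proposition}[Small demand]\label{prop:small}
Let $g=\exp\exp(O(K^2))$, where $K=O(\xi^{-4}(\xi^{-1}+\ln k))$. Every core instance has a solution, computable in time $g\cdot\poly(|D|)$, with $\wsmc(M)\le g$ and $\mc(M)\le g\,n^g$. If $k=1$, then $\mc(M)\le g$.
\end{proposition}

\begin{proposition}[Large demand]\label{prop:large}
There are $k_0=\exp\exp(O(\xi^{-5}))$ and $g=\exp\exp\exp(O(\xi^{-5}))$ such that every core instance with $k\ge k_0$ has a solution, computable in time $g\cdot\poly(|D|)$, with $\mc(M)\le g$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\ge n>1$, replace $k$ by $\max\{n,k_0\}$, which changes no valuation. Apply Proposition~\ref{prop:reduction} with $\alpha=1$. Solve the core instances by Proposition~\ref{prop:large} if $k\ge k_0$, and by Proposition~\ref{prop:small} otherwise. In the latter case $K=\exp(O(\xi^{-5}))$, and $K=O(\xi^{-5})$ if $k=1$.
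\end{proof}

\section{Setup for Complete Proofs}\label{sec:setup}

\subsection{Basic Lemmas}

Let $\PP_k:=\{x\in[0,1]^n:\sum_ix_i\le k\}$. Every $x\in\PP_k$ is the vector of marginals of a random set of size at most $k$, and this set has value $v\cdot x$. A menu consisting of such options is \emph{linear}, and we write its options as $(x,p)$.

Any menu can be made linear without changing any payment or increasing any $a_i$. Replace $(S,p)$ by all options obtained by selecting at most $k$ items from each realization of $S$. In a linear menu, the chosen $x_i$ is nondecreasing in $v_i$ when $v_{-i}$ is fixed, as one sees by adding two incentive inequalities.

The next lemma records three standard facts. The third is a correlation-gap bound~\cite{Yan11}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] For every set $S$, $v(S)=\min_{\theta\ge0}\{k\theta+\sum_{i\in S}(v_i-\theta)^+\}$.
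\item[(b)] If the values are independent and at most $y$, then $\Var(V)\le y\,\E[V]$.
\item[(c)] If the values are independent, then $k\theta_1+\sum_i\E(v_i-\theta_1)^+\le2\E[V]$ for some $\theta_1\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every $\theta$ gives an upper bound. Equality holds at the $k$-th largest value in $S$, or at $0$ if $|S|<k$.

(b) Let $V_i$ be $V$ with $v_i$ set to zero. Then $0\le V-V_i\le y$ and $\sum_i(V-V_i)\le V$. The Efron--Stein inequality gives $\Var(V)\le\sum_i\E(V-V_i)^2\le y\,\E[V]$.

(c) Let $Z_y$ count the values above $y$, and let $\theta_1=\inf\{y\ge0:\E Z_y\le k\}$. The left side equals $\int_0^\infty\min\{k,\E Z_y\}\,dy$, while $\E[V]=\int_0^\infty\E\min\{k,Z_y\}\,dy$. By independence,
\[\E\min\{k,Z_y\}\ge k\,\E\big[1-(1-1/k)^{Z_y}\big]\ge k\big(1-e^{-\E Z_y/k}\big)\ge\tfrac12\min\{k,\E Z_y\}.\qedhere\]
\end{proof}

\subsection{Nudging}

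The \emph{regret} of $v$ for an option $(S,p)\in M$ is $u_M(v)-(v(S)-p)$. Suppose all prices are multiplied by $1-\gamma$, and $v$ then chooses the option whose old price was $p'$. Comparing this choice with $(S,p)$ gives
\begin{equation}\label{eq:nudge}
p'\ge p-\text{regret}/\gamma .
\end{equation}
Below, \emph{discounting} means doing this with $\gamma=\xi^2$. It changes neither the $a_i$ nor the complexity of a menu. The next two lemmas do not need independence.

\begin{lemma}\label{lem:nudge}
Suppose $\E[V]=O(U)$, and a random option $(S,p)\in M$, jointly distributed with $v$, has expected regret $O(\xi^3)$. Then the discounted menu earns at least $\E[p]-O(\xi)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:nudge} it earns at least $(1-\xi^2)(\E[p]-O(\xi))$. Also $p\le V+\text{regret}$, so $\xi^2\E[p]=O(\xi)$.
\end{proof}

Following~\cite[Section~7]{KMSSW19}, call $D$ and $\tilde D$ \emph{close} if both have $\E[V]=O(U)$ and there is a coupling $(v,\tilde v)$ such that, for every menu,
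\begin{equation}\label{eq:close}
\E[v(S)-\tilde v(S)]+\E[\tilde v(\tilde S)-v(\tilde S)]=O(\xi^3).
\end{equation}
Here $S$ and $\tilde S$ are the allocations chosen by $v$ and $\tilde v$. The bound $\E\|v-\tilde v\|_1=O(\xi^3)$ implies~\eqref{eq:close}.

\begin{lemma}\label{lem:close}
If $D$ and $\tilde D$ are close and $M'$ is $M$ discounted, then $\OBJ_{M'}(D)\ge\OBJ_M(\tilde D)-O(\xi)$. The same holds with $D$ and $\tilde D$ exchanged.
\end{lemma}

\begin{proof}
Give $v$ the option chosen by $\tilde v$. Since $\tilde v$ prefers that option to the choice of $v$, the regret is at most $v(S)-\tilde v(S)+\tilde v(\tilde S)-v(\tilde S)$. Apply Lemma~\ref{lem:nudge}.
\end{proof}

\subsection{Averaging over Positions}

A \emph{model} consists of a finitely supported random vector $w\in\mathbb R_+^m$ and a random object $Z$ independent of $w$. The object $Z$ determines a \emph{background} $s\in\mathbb R_+^n$ and distinct items $I_1,\dots,I_m$. The buyer's type in the model is
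\[\tilde v(w,Z):=s+\sum_{j=1}^m w_j\,e_{I_j},\]
where $e_i$ is a standard basis vector. A \emph{rule} assigns $X(w)\in[0,1]^m$ and $P(w)\ge0$ to each $w$ in the support. It is \emph{truthful} if, for all $w$ and $w'$,
\[w\cdot X(w)-P(w)\ge\max\{0,\ w\cdot X(w')-P(w')\}.\]

\begin{lemma}[Averaging]\label{lem:avg}
Let $M$ be linear and let $(x,p)$ be the option chosen by $\tilde v(w,Z)$. Put
\[X_j(w):=\E_Z[x_{I_j}],\qquad \bg(w):=\E_Z[s\cdot x],\qquad \bar p(w):=\E_Z[p].\]
Then $X_j(w)\le\E[a_{I_j}(M)]$, and there is $P\ge\bar p-\bg$ such that $(X,P)$ is a truthful rule.
\end{lemma}

\begin{proof}
The bound on $X_j$ is immediate. Let $P=\bar p-\bg$. If $\tilde v(w,Z)$ takes the option chosen by $\tilde v(w',Z)$, with the same $Z$, her utility averaged over $Z$ is $w\cdot X(w')-P(w')$. For each $Z$, the utility is largest at $w'=w$ and is nonnegative there. This gives the truthfulness inequalities.

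If $P$ has a negative minimum, subtract this minimum from all prices. Comparisons between reports are unchanged. Some report now has price zero, so utilities remain nonnegative.
\end{proof}

\section{Outline and Proofs: Reduction from Unbounded to Bounded}\label{sec:reduction}

This section proves Proposition~\ref{prop:reduction}. We fix a scale, show that some core instance has a large optimum, and then convert its solution back. Let
\[\rho_i(y):=\sup_{p\ge y}\ p\Pr[v_i\ge p].\]

\subsection{Step 1: Fixing the Scale}

\begin{lemma}\label{lem:scale}
If $R\ge4\REV(D)$, then $\sum_i\rho_i(R)\le R$ and $\E[V(v\wedge R)]\le8R$.
\end{lemma}

\begin{proof}
Pricing the grand bundle at $R$ shows that $\Pr[\max_iv_i\ge R]\le1/4$. Now offer each item $i$ alone at a price $p_i\ge R$. It sells whenever $v_i\ge p_i$ and all other values are below $R$. Hence $\frac34\sum_i\rho_i(R)\le\REV(D)$.

Let $y=\E[V(v\wedge R)]$ and suppose $y>8R$. By Lemma~\ref{lem:basic}(b) and Chebyshev's inequality, the grand bundle sells at price $y/2$ with probability at least $1/2$. This earns more than $2R$, a contradiction.
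\end{proof}

Start at $R_0=\max_i\rho_i(0)\le\REV(D)$, and double $R$ until both inequalities hold. The final $R$ is at most $8\REV(D)$. There are $O(\log n)$ doublings, because $\sum_i\rho_i(R)\le nR_0$ and $\E[V(v\wedge R)]\le nR_0(1+\ln(R/R_0))$. The expectation can be computed from the formula $\int_0^R\E\min\{k,Z_y\}\,dy$ by dynamic programming.

Rescale so that $R=1$. Then $\REV(D)\ge1/8$, $\sum_i\rho_i(1)\le1$, and for all $y\ge1$,
\begin{equation}\label{eq:tails}
\sum_i\Pr[v_i\ge y]\le1/y,\qquad \E[V(v\wedge y)]\le10+\ln y .
\end{equation}
The second bound follows by integrating the first. (We write $10$ rather than $8$ for use in Appendix~\ref{app:samples}.)

For each $t\in\{\eps^{-10l}:l=1,\dots,1/\eps\}$, put $t':=t/\eps^3$. Let $D^t$ be $D$ conditioned on all values being below $t$, and let $\beta_i:=\rho_i(t')$. We have $t'\le T$ and $11+\ln t'\le U$, so $(D^t,\beta)$ is a core instance.

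\subsection{Step 2: Bounding the Optimal Revenue}

\begin{lemma}\label{lem:upper}
For some $t$, the instance $(D^t,\beta)$ has $\OPT\ge(1-2\eps)\REV(D)-O(\eps)$.
\end{lemma}

\begin{proof}
Take a linear menu $M$ earning at least $(1-\eps)\REV(D)$, and let $(x,p)$ be the option bought. The intervals $(\eps t,\,t/\eps^9]$ are disjoint. So for some $t$, payments in this interval contribute at most $\eps\REV(D)$. Let $M_0$ consist of the options priced at most $\eps t$, and let $a_i=a_i(M_0)$. We bound the remaining payments in three groups.

\emph{Payments of at most $\eps t$.} A type making such a payment pays the same in $M_0$. Types with some value at least $t$ have probability at most $1/t$. So this group contributes at most $\REV_{M_0}(D^t)+\eps$.

\emph{Payments above $t/\eps^9$ by types with all values below $t'$.} Here $p\le Y:=V(v\wedge t')$. By Lemma~\ref{lem:basic}(b) and~\eqref{eq:tails}, $\E[Y^2]\le t'U+U^2\le 2t'U$. The contribution is at most $\E[Y^2]\,\eps^9/t=O(\eps)$.

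\emph{Payments by types with some value at least $t'$.} Fix $i$ and $v_{-i}$, and define
\[h(y):=u_M(y,v_{-i})-a_iy+\eps t.\]
This function is convex. It is nonnegative because $M_0$ contains an option with $x_i=a_i$. It has the nondecreasing subgradient $h'(y):=x_i(y,v_{-i})-a_i\le1-a_i$. Since $p=v\cdot x-u_M(v)$,
\begin{equation}\label{eq:pay}
p\le\big(v_ih'(v_i)-h(v_i)\big)+\eps t+V(v_{-i}).
\end{equation}
Let $y_z:=\inf\{y\ge t':h'(y)\ge z\}$. If $y\ge t'$ and $h'(y)>0$, then $h(y)\ge\int_0^{h'(y)}(y-y_z)\,dz$. Therefore, for every $y\ge t'$,
\[yh'(y)-h(y)\le\int_0^{1-a_i}y_z\,\I(y\ge y_z)\,dz .\]
The right side is nonnegative for all $y$, and its expectation at $y=v_i$ is at most $(1-a_i)\beta_i$.

Apply~\eqref{eq:pay} with $i$ the item of highest value. The first term contributes at most $\sum_i\beta_i(1-a_i)$, and the second at most $\eps t/t'$. For the third, use
\[V(v_{-i})\le V(v_{-i}\wedge t')+\sum_{j\ne i}v_j\,\I(v_j\ge t').\]
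By independence, the first part contributes at most $\sum_i\Pr[v_i\ge t']\cdot U\le U/t'$. Given $v_j\ge t'$, some other value is at least $v_j$ with probability at most $1/v_j$. So the second part contributes at most $\sum_j\Pr[v_j\ge t']\le1/t'$.

The three groups total at most $\OBJ_{M_0}(D^t)+O(\eps)$.
\end{proof}

\subsection{Step 3: Adding Expensive Options}

\begin{lemma}\label{lem:lower}
Let $M$ be any menu, let $a_i=a_i(M)$, and let $A\subseteq\{i:1-a_i\ge\eps\}$. For $i\in A$, choose $p_i\ge t'$ with $p_i\Pr[v_i\ge p_i]\ge(1-\eps)\beta_i$, and add the option $(\{i\},(1-\eps)(1-a_i)p_i)$. On $D$, the new menu earns at least
\[(1-O(\eps))\Big(\REV_M(D^t)+\sum_{i\in A}\beta_i(1-a_i)\Big).\]
\end{lemma}

\begin{proof}
Each new price exceeds $t$. So types with all values below $t$ behave as in $M$, and they have probability at least $1-1/t$.

Now let $i\in A$, $v_i\ge p_i$ and $V(v_{-i})<t/\eps$. The new option for $i$ gives utility at least $a_iv_i+\eps^2t'=a_iv_i+t/\eps$. Every other option gives at most $a_iv_i+V(v_{-i})$. So this type buys the new option for $i$.

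By~\eqref{eq:tails} and Markov's inequality, $\Pr[V(v_{-i})\ge t/\eps]\le1/t+U\eps/t\le\eps$, and this event is independent of $v_i$. All the events we have counted are disjoint, so their revenues add.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Take the solution $(M,\Phi)$ with the largest $\Phi$. By Lemma~\ref{lem:upper}, its objective is at least $(1-2\eps)\REV(D)-O(\eps)$. Items with $1-a_i<\eps$ contribute at most $\eps$ to it. Among the other items, let $A$ consist of the (at most) $\lceil\alpha n\rceil$ with the largest $\beta_i(1-a_i)$. Apply Lemma~\ref{lem:lower}, and use $\REV(D)\ge1/8$ to absorb the additive errors.
\end{proof}

\section{Outline and Proofs: Small Demand}\label{sec:small}

This section proves Proposition~\ref{prop:small}. We build a model in which a bounded number of \emph{slots} hold all the values that matter. A linear program for the slots then captures $\OPT$, and the buyer is allowed to choose which items fill the slots.

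The parameters are
\[Q:=kT^2,\quad J:=Q^2,\quad K:=\lceil3\xi^{-4}\ln Q\rceil,\quad H:=2^{K^2},\quad \chi:=1/(5Q^3HK).\]
No set is worth more than $kT$. So an event of probability $O(1/Q)$ affects expected values and payments by only $O(1/T)$. For a set $c$ of items, $\lambda(c)$ and $\beta(c)$ denote sums over $c$.

\subsection{Step 1: Classes}

Round each $v_i$ down to $\hat v_i$ in the set of \emph{levels} $\{0\}\cup\{(\xi^3/k)(1+\xi^4)^l:l\ge0\}$. At most $K$ levels occur. Write $v_i$ as a nonincreasing function of a uniform variable $\omega_i\in[0,1]$, independently across items.

Choose a level $\tau$ and numbers $q_i\in[0,1]$ with $\sum_iq_i=\min\{n,4J\}$ such that, almost surely,
\[\hat v_i\ge\tau\text{ when }\omega_i<q_i,\qquad \hat v_i\le\tau\text{ when }\omega_i>q_i.\]
If $n\le4J$, take $\tau=0$ and $q_i=1$. Otherwise let $\tau$ be the largest level with $\sum_i\Pr[\hat v_i\ge\tau]\ge4J$, and take $q_i$ between $\Pr[\hat v_i>\tau]$ and $\Pr[\hat v_i\ge\tau]$.

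The \emph{weight} of item $i$ is $\lambda_i:=q_i+\beta_i$, so $\sum_i\lambda_i\le5Q^2$. An item is \emph{heavy} if $H\lambda_i\ge1$ and \emph{light} if $0<H\lambda_i<1$. A light item is \emph{marked} when $\omega_i<H\lambda_i$. Let $\phi_i$ be the law of $\hat v_i$ given that $i$ is marked. Put $\psi_i(\ell):=0$ if $\phi_i(\ell)<\chi$, and otherwise let $\psi_i(\ell)$ be $\phi_i(\ell)$ rounded down to a power of $1-\xi^4$.

Two light items belong to the same \emph{class} if they agree on three things:
\begin{itemize}
\item the vector $\psi_i$;
\item the smallest level in the support of $\phi_i$;
\item the ratio $\beta_i/\lambda_i$, rounded down to a multiple of $\xi/(5Q^2)$.
\end{itemize}
The number of classes is at most
\[C:=K\,(1+5Q^2/\xi)\,\big(2+\xi^{-4}\ln(1/\chi)\big)^K=K^{O(K)}.\]
Since $H=2^{K^2}$, it follows that $H\ge2Q^2C^2/\xi^8$. For a class $c$, write $\psi_c$ for the common vector. Its total mass satisfies $|\psi_c|\ge1-2\xi^4$.

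A class is \emph{thick} if $\lambda(c)\ge1/(QC)$. Items of the other classes, and items of weight zero, are \emph{idle}. Their total weight is at most $1/Q$, and we never offer them.

\subsection{Step 2: The Model}

In a thick class $c$, \emph{keep} a marked item $i$ at level $\ell$ with probability $\psi_c(\ell)/\phi_i(\ell)$, using an independent coin. Item $i$ is then kept with probability $\pi_i:=H\lambda_i|\psi_c|$. Given that it is kept, its level has law $\psi_c/|\psi_c|$, which does not depend on $i$.

The number of kept items in $c$ has mean $\nu_c:=H\lambda(c)|\psi_c|\ge QC/\xi^8$. Let $\mathcal G$ be the event that, in every thick class, this number is within $\xi^4\nu_c$ of its mean. Chebyshev's inequality gives $\Pr[\mathcal G]\ge1-1/Q$.

Class $c$ gets $N_c:=\lfloor(1-\xi^4)\nu_c\rfloor\ge(1-2\xi^4)\nu_c$ slots. On $\mathcal G$, fill them with a uniformly random sequence of distinct kept items of $c$. Each heavy item forms a class of its own and fills that class's single slot. In total there are $m\le5Q^2H$ slots. Let $I_j$ be the item in slot $j$, and put $w_j:=\hat v_{I_j}$.

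Obtain $\tilde v$ from $\hat v$ by setting to zero the marked items of thick classes that fill no slot, and the idle items with $\omega_i<q_i$. Let $\tilde D$ be the law of $\tilde v$ given $\mathcal G$. Let $s$ be $\tilde v$ with the slot items set to zero, and let $Z:=(s,I_1,\dots,I_m)$.

Condition on the set of kept items, on the slot assignment, and on the values of the light and weight-zero items that are not kept. The $w_j$ are still independent, with law $\psi_c/|\psi_c|$ in a thick class and the law of $\hat v_i$ for a heavy item. So, given $\mathcal G$, the pair $(w,Z)$ is a model. It has two further properties:
\begin{enumerate}
\item[(M1)] Every coordinate of $s$ is at most $\tau$. This holds because $H\lambda_i\ge q_i$.
\item[(M2)] In each class, the slots hold the largest coordinates of $\tilde v$. This holds because an unmarked value is at most the smallest marked level, which is common to the class.
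\end{enumerate}

\begin{lemma}\label{lem:smallclose}
$D$ and $\tilde D$ are close.
\end{lemma}

\begin{proof}
On $\mathcal G$ use the coupling above, and otherwise draw $\tilde v$ afresh from $\tilde D$. The failure of $\mathcal G$ costs $O(1/T)$. On $\mathcal G$ we have $\tilde v\le v$. This bounds $\E[V(\tilde v)]$ and the second term of~\eqref{eq:close}.

For the first term, let $x\in\PP_k$ give the probabilities with which $v$ uses each item of her chosen allocation $S$. Then $x$ depends only on $v$, and $v(S)-\tilde v(S)\le(v-\tilde v)\cdot x$. Rounding to levels contributes at most $\xi^4U+\xi^3$ in expectation. A value can be set to zero in four ways.
\begin{itemize}
\item An idle item has $\omega_i<q_i$. This has total probability at most $1/Q$.
\item A marked item is at a level with $\psi_c(\ell)=0$. This has total probability at most $5Q^2HK\chi=1/Q$.
\item Another marked item is not kept. Given all the $\omega_i$, this has probability at most $\xi^4$ for each item.
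\item A kept item fills no slot. Given all the $\omega_i$ and the coins, on $\mathcal G$, this has probability at most $3\xi^4$ for each item.
\end{itemize}
The first two cost $O(1/T)$. The last two cost at most $4\xi^4\E[v\cdot x]\le4\xi^3$.
\end{proof}

\subsection{Step 3: The Linear Program}

The variables are a truthful rule $(X,P)$ and a number $\alpha_c\in[0,1]$ for each thick or heavy class. We require $\sum_jX_j(w)\le k$, and $X_j(w)\le\alpha_c$ for each slot $j$ of $c$. We also require symmetry: $X(\sigma w)=\sigma X(w)$ and $P(\sigma w)=P(w)$ for all permutations $\sigma$ of the slots within classes. Let $\Phi$ be the maximum of
\[\E[P(w)]+\sum_c\beta(c)(1-\alpha_c).\]

\begin{lemma}\label{lem:smallLP}
$\Phi\ge\OPT-O(\xi)$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:close} and~\ref{lem:smallclose}, some linear menu $M$ has $\OBJ_M(\tilde D)\ge\OPT-O(\xi)$. Write $a_i=a_i(M)$, and take $(X,P)$ from Lemma~\ref{lem:avg}. Let $\kappa(w):=k-\sum_jX_j(w)\in[0,k]$ be the unused capacity. By (M1), $\bg\le\tau\kappa$, so $P\ge\bar p-\tau\kappa$.

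\emph{The reward for holding items back.} Let $\bar a_c:=\sum_{i\in c}\lambda_ia_i/\lambda(c)$. For a slot $j$ of a thick class,
\[X_j(w)\le\E[a_{I_j}]\le\sum_{i\in c}\frac{a_i\pi_i}{N_c\Pr[\mathcal G]}\le\bar a_c+O(\xi^4).\]
For a heavy class, $X_j(w)\le\bar a_c$. Within a class, $\beta_i/\lambda_i$ is constant up to rounding. Rounding and idle items together account for at most $\xi+1/Q$. Hence
\[\sum_c\beta(c)(1-\bar a_c)\ge\sum_i\beta_i(1-a_i)-O(\xi).\]

\emph{A substitute for the background.} Let $z(w)$ put mass $1/J$ on each of the $J$ slots with the largest values, or on all slots if $m<J$. Put $\tp(w):=w\cdot z(w)$ and $\bar\tau:=\E[\tp(w)]$. Lemma~\ref{lem:basic}(b) for a $J$-demand buyer gives $\E|\tp(w)-\bar\tau|\le T/\sqrt J=T/Q$.

We claim that $\bar\tau\ge(1-2/J)\tau$. We may assume $\tau>0$, so $\sum_iq_i=4J$. For $i$ in a thick class $c$,
\[H\lambda_i\sum_{\ell\ge\tau}\psi_c(\ell)\ge(1-\xi^4)q_i-H\lambda_iK\chi .\]
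Summed over $i\in c$, the left side is $\nu_c\Pr[w_j\ge\tau]$ for a slot $j$ of $c$. A heavy slot has $\Pr[w_j\ge\tau]\ge q_i$. So the expected number of slots with $w_j\ge\tau$ is at least $(1-3\xi^4)(4J-1/Q)-1/Q\ge2J$. By Chebyshev's inequality, there are fewer than $J$ of them with probability at most $2/J$. This proves the claim.

Now define
\[X':=(1-k/J)X+\kappa z,\qquad P':=(1-k/J)P+\kappa\bar\tau .\]
Then $X'\le1$, $\sum_jX'_j\le k$, and $X'_j\le\bar a_c+O(\xi^4)$. By the claim, $\E[P']\ge\E[\bar p]-O(\xi)$. The utility of $w$ for the report $w'$ is
\[(1-k/J)\big(w\cdot X(w')-P(w')\big)+\kappa(w')\big(w\cdot z(w')-\bar\tau\big).\]
We have $w\cdot z(w')\le\tp(w)$, with equality at $w'=w$. So reporting $w$ has regret at most $2k|\tp(w)-\bar\tau|$, whose mean is at most $2/T$.

Apply Lemma~\ref{lem:nudge} to the options $(X'(w),P'(w))$, viewing the slots as items. The choices from the discounted menu form a truthful rule with revenue at least $\E[\bar p]-O(\xi)$ and the same bounds on allocations. The law of $w$ is invariant under permutations within classes. So averaging over these permutations makes the rule symmetric and preserves truthfulness and revenue~\cite{DW12}. Take $\alpha_c=\min\{1,\bar a_c+O(\xi^4)\}$.
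\end{proof}

\subsection{Step 4: The Menu}

Partition each thick or heavy class into \emph{cells}. If $k\ge2$, every cell is a single item.

If $k=1$, let $\eta:=1/(5Q^3H)$. Heavy items, and items with $\pi_i>\eta$, are cells by themselves. Pack the other items of each class greedily, closing a cell as soon as its total $\pi$ exceeds $\eta$. There are $\poly(H)$ cells. Two kept items share a cell with probability at most $2\eta\sum_i\pi_i\le2/Q$. A thick class has at least $N_c$ cells, since every cell has total $\pi$ at most $1$.

Take an optimal solution $(X,P,\alpha)$ of the program. The menu has one option for each $w'$ and each injective map $F$ from slots to cells of the same class. This option costs $P(w')$. It draws a set of at most $k$ slots with marginals $X(w')$, and awards their cells under $F$. Thus $a_i\le\alpha_c$ for $i\in c$, and $a_i=0$ for idle items.

\begin{proof}[Proof of Proposition~\ref{prop:small}]
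Consider the type $\tilde v(w,Z)$ and an option $(w',F)$. Let $y_j$ be the largest value in the cell $F(j)$. The option has value $y\cdot X(w')$. By (M2), $y\le\sigma w$ for some permutation $\sigma$ within classes. By truthfulness and symmetry, the utility is at most $w\cdot X(w)-P(w)$.

If $I_1,\dots,I_m$ lie in distinct cells, the option with $w'=w$ and $I_j\in F(j)$ attains this bound at price $P(w)$. This fails with probability $O(1/Q)$, and then we assign the null option. Since $P\le kT$, the expected regret and the expected lost payment are $O(1/T)$. Lemma~\ref{lem:nudge} gives objective at least $\Phi-O(\xi)$ on $\tilde D$, and Lemma~\ref{lem:close} gives the same on $D$. Together with Lemma~\ref{lem:smallLP}, this shows that the twice-discounted menu and $\Phi$ are a solution.

There are at most $K^m$ vectors $w'$, and $m=\exp(O(K^2))$. If $k\ge2$, the at most $n^m$ options for a fixed $w'$ form one orbit under permutations of items within classes. If $k=1$, there are at most $\poly(H)^m$ options for a fixed $w'$. The classes and the law of $w$ are read off the marginals, and the program has $\exp\exp(O(K^2))$ variables and constraints. The buyer finds her best $F$ for each $w'$ by sorting.
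\end{proof}

\section{Outline and Proofs: Large Demand}\label{sec:large}

This section proves Proposition~\ref{prop:large}. We separate values into \emph{big} values and \emph{dust}, and group the items into bundles. A bundle will be worth its one big value, if it has one, plus a predictable amount of dust. Lemma~\ref{lem:plant} is the key step: whole bundles deliver as much dust as any mechanism does, without giving big values away more cheaply.

\subsection{Step 1: Big Values and Dust}

For $\Delta\in(0,1]$, define the levels $\mathcal L(\Delta):=\{\Delta(1+\xi^4)^l:l\ge0\}\cap[0,T]$, and put
\[d(\Delta):=|\mathcal L(\Delta)|+4\xi^{-4}+2,\qquad C(\Delta):=\big(1+d(\Delta)\,\xi^{-13}\big)^{d(\Delta)}.\]
Define a sequence of scales and the threshold $k_0$ by
\[\Delta_0:=1,\qquad \Delta_{l+1}:=\frac{\Delta_l^2}{C(\Delta_l)\,T^5},\qquad \Delta_*:=\Delta_{\xi^{-4}},\qquad k_0:=\lceil4U/\Delta_*\rceil.\]
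The numbers $y_l=\ln\ln(T/\Delta_l)$ satisfy $y_{l+1}\le y_l+\ln y_l+O(\ln(1/\xi))$. Hence $y_l=O(\xi^{-5})$ for $l\le\xi^{-4}$, and $k_0=\exp\exp(O(\xi^{-5}))$.

Let $k\ge k_0$, and take $\theta_1$ from Lemma~\ref{lem:basic}(c). Then $\theta_1\le2U/k\le\Delta_*/2$, so
\[\sum_i\E[v_i\,\I(v_i>\Delta_*)]\le2\sum_i\E(v_i-\theta_1)^+\le4U.\]
One of the $\xi^{-4}$ intervals $(\Delta_{l+1},\Delta_l]$ contributes at most $4\xi^3$ to this sum. Call it $(\delta,\Delta]$, and write $\mathcal L$, $d$, $C$ for the quantities at this $\Delta$.

A value is \emph{big} if it exceeds $\Delta$. The expected number of big values is at most $4U/\Delta$. If $v_i$ is big, let $b_i$ be $v_i$ rounded down into $\mathcal L$, and otherwise let $b_i=0$.

The \emph{dust} $r_i$ equals $v_i\,\I(v_i\le\delta)$ if $v_i$ is not big. If $v_i$ is big, $r_i$ is a fresh draw from the law of that quantity given $v_i\le\Delta$ (or zero, if this event is null). Then $r$ is independent of $b$, all $r_i\le\delta$, and
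\begin{equation}\label{eq:br}
\E\|v-(b+r)\|_1\le4\xi^3+4U\xi^4+4U\delta/\Delta=O(\xi^3).
\end{equation}

Let $\mu_i(\theta):=\E(r_i-\theta)^+$. Then $k\theta_1+\sum_i\mu_i(\theta_1)\le2U+4U\delta/\Delta\le3U$. Put $U_1:=12U/\xi^4$, and let $\theta_0$ be the least $\theta\ge0$ with $\sum_i\mu_i(\theta)\le U_1$. Thus $\theta_0\le\theta_1$, and $\sum_i\mu_i(\theta_0)=U_1$ if $\theta_0>0$. Define the grid
\[\Theta:=\{\theta_0+l\xi^3/k:\ l=0,1,\dots,4\xi^{-4}\}.\]
Its largest point is at least $4U/k$. Let $\theta_1'$ be the least grid point that is at least $\theta_1$.

\subsection{Step 2: Bundles and the Model}

The \emph{profile} of item $i$ is the vector
\[z_i:=\Big((\ell\Pr[b_i=\ell])_{\ell\in\mathcal L},\ (\mu_i(\theta))_{\theta\in\Theta},\ \beta_i\Big)\in\mathbb R_+^d,\]
and its \emph{weight} is $\lambda_i:=\|z_i\|_1$. We have $\sum_i\lambda_i\le4U+|\Theta|U_1+1\le\xi^{-10}$. Items of weight zero are never offered. For every other item, round $z_i/\lambda_i$ down coordinatewise to multiples of $\xi^{13}/d$, and call the result $\phi_i$. Items with the same $\phi_i$ form a class. There are at most $C$ classes, and
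\begin{equation}\label{eq:profile}
\lambda_i\phi_i\le z_i,\qquad\sum_i\|z_i-\lambda_i\phi_i\|_1\le\xi^3 .
\end{equation}

Let $\eta:=\Delta^2/T^2$. An item of weight above $\eta$ is a bundle by itself. Pack the other items of each class greedily, closing a bundle as soon as its weight exceeds $\eta$. This gives bundles $B_1,\dots,B_m$ with $m\le C+\xi^{-10}/\eta$. Write $\lambda(B_j)$, $\beta(B_j)$ and $\mu(B_j,\theta)$ for sums over $B_j$, and $\phi^j$ for its common rounded profile. Since $\delta=\eta/(CT^3)$,
\begin{equation}\label{eq:params}
m\delta\le T^{-2},\qquad m\le k,\qquad \mu(B_j,\theta)\le2\eta\quad(\theta\in\Theta).
\end{equation}
The last bound follows from $\lambda(B_j)\le2\eta$ for a packed bundle, and from $r_i\le\delta$ for a single item.

The model is built from the dust $r$ and the following independent draws for each bundle $B_j$.
\begin{itemize}
\item The value $w_j$ equals $\ell\in\mathcal L$ with probability $\lambda(B_j)\phi^j(\ell)/\ell$, and is zero otherwise. These probabilities sum to at most $2\eta/\Delta$ for a packed bundle, and to at most $\Pr[b_i>0]$ for a single item.
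\item The number $N_j$ is uniform on $\{1,\dots,T\}$.
\item There are $N_j$ \emph{planted positions}, drawn independently from $B_j$ with probabilities $\lambda_i/\lambda(B_j)$. Repetitions are allowed. The first planted position is $I_j$.
\end{itemize}
The background $s$ is $r$ with every planted position raised to $\delta$. The object $Z$ consists of $r$, the $N_j$ and the planted positions. Put $\tilde b:=\sum_jw_je_{I_j}$, so that $\tilde v=s+\tilde b$, and let $\tilde D$ be the law of $\tilde v$. By~\eqref{eq:params} and~\eqref{eq:profile},
\begin{equation}\label{eq:model}
\|s-r\|_1\le mT\delta\le1/T,\qquad\sum_j\Pr[w_j>0]\le4U/\Delta .
\end{equation}

\begin{lemma}\label{lem:largeclose}
$D$ and $\tilde D$ are close.
\end{lemma}

\begin{proof}
By~\eqref{eq:profile}, we can independently set coordinates of $b$ to zero to obtain $b'$ with $\Pr[b'_i=\ell]=\lambda_i\phi_i(\ell)/\ell$ and $\E\|b-b'\|_1\le\xi^3$. Each coordinate of $b'$ has the same law as the corresponding coordinate of $\tilde b$. On a single-item bundle we couple them to be equal.

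On a packed bundle, let $\pi_j:=\Pr[w_j>0]\le2\eta/\Delta$. The zero vector is at least as likely under $b'$ as under $\tilde b$. Each vector with one nonzero coordinate is at least $1-\pi_j$ times as likely. So the two restrictions can be coupled to differ with probability at most $\pi_j^2$. They have equal expected $\ell_1$ norms, so their expected norms on the event that they differ are also equal. For $\tilde b$ this is at most $T\pi_j^2$. Hence
\[\E\|b'-\tilde b\|_1\le2T\sum_j\pi_j^2\le2T\cdot\frac{2\eta}{\Delta}\cdot\frac{4U}{\Delta}=\frac{16U}{T}.\]
The coupling can be carried out independently of $r$. With~\eqref{eq:br} and~\eqref{eq:model}, we get $\E\|v-\tilde v\|_1=O(\xi^3)$.
\end{proof}

\subsection{Step 3: The Linear Program}

For $X\in[0,1]^m$, define
\[\bar h_X(\theta):=k\theta+\sum_jX_j\,\mu(B_j,\theta),\qquad\Gamma(X):=\min_{\theta\in\Theta}\bar h_X(\theta).\]
The function $\Gamma$ is concave, piecewise linear and nondecreasing, and $0\le\Gamma(X)\le\bar h_X(\theta_1')\le4U$. It estimates the value of the dust when each bundle $B_j$ is awarded with probability $X_j$.

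The variables of the program are a truthful rule $(X,P)$ and numbers $\alpha_j$, subject to $\xi^4\le X_j(w)\le\alpha_j\le1$. Let $\Phi$ be the maximum of
\begin{equation}\label{eq:LP}
\E\big[P(w)+\Gamma(X(w))\big]+\sum_j\beta(B_j)(1-\alpha_j).
\end{equation}
One extra variable for each $w$ turns this into a linear program.

\begin{lemma}\label{lem:plant}
For every linear menu, the quantities of Lemma~\ref{lem:avg} satisfy $\E[\bg(w)-\Gamma(X(w))]\le O(\xi^3)$.
\end{lemma}

\begin{proof}
Fix $w$ and $\theta\in\Theta$. Expectations below are over $Z$, and $x(\cdot)$ denotes the allocation chosen by a type. Since $x\in\PP_k$, \eqref{eq:model} gives
\[\bg(w)\le\frac1T+k\theta+\sum_j\sum_{i\in B_j}\E\big[(r_i-\theta)^+x_i(\tilde v)\big].\]
Items of weight zero are absent from the sum because they have $\mu_i(\theta)=0$. A bundle with $w_j>0$ contributes at most $\mu(B_j,\theta)\le2\eta$.

Let $w_j=0$ and $i\in B_j$. Let $\tilde v^{i}$ be $\tilde v$ with coordinate $i$ raised to $\delta$. By monotonicity, $x_i(\tilde v)\le x_i(\tilde v^i)$. Moreover, $\tilde v^i$ is independent of $r_i$. Put $\zeta_i:=\mu_i(\theta)-\lambda_i\phi^j(\theta)\ge0$. Using $\lambda(B_j)\phi^j(\theta)\le\mu(B_j,\theta)$, the contribution of $B_j$ is at most
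\[\sum_{i\in B_j}\mu_i(\theta)\,\E[x_i(\tilde v^i)]\le\mu(B_j,\theta)\sum_{i\in B_j}\frac{\lambda_i}{\lambda(B_j)}\,\E[x_i(\tilde v^i)]+\sum_{i\in B_j}\zeta_i .\]

Let $G(N)\in[0,1]$ be the expected allocation of the first planted position of $B_j$ when $N$ positions are planted there. Since $w_j=0$, the type depends on these positions only through the set that they form. So every planted position has expected allocation $G(N)$. Raising an item drawn with probability $\lambda_i/\lambda(B_j)$ is the same as planting one more position. The weighted average above is therefore
\[\E[G(N_j+1)]=\E[G(N_j)]+\frac{G(T+1)-G(1)}{T}\le X_j(w)+\frac1T .\]

Sum over the bundles, using $\sum_i\zeta_i\le\xi^3$ and $\sum_i\mu_i(\theta)\le U_1$:
\[\bg(w)\le\bar h_{X(w)}(\theta)+\frac{1+U_1}{T}+\xi^3+2\eta\,|\{j:w_j>0\}| .\]
Minimize over $\theta\in\Theta$ and average over $w$. By~\eqref{eq:model}, the last term has mean at most $8\eta U/\Delta=O(\xi^3)$.
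\end{proof}

\begin{lemma}\label{lem:largeLP}
$\Phi\ge\OPT-O(\xi)$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:close} and~\ref{lem:largeclose}, some linear menu $M$ has $\OBJ_M(\tilde D)\ge\OPT-O(\xi)$. Take $(X,P)$ from Lemma~\ref{lem:avg}, and put $\alpha_j:=\sum_{i\in B_j}\lambda_ia_i(M)/\lambda(B_j)$. Then $X_j\le\alpha_j$. The last coordinate of~\eqref{eq:profile} gives
\[\sum_j\beta(B_j)(1-\alpha_j)\ge\sum_i\beta_i(1-a_i(M))-\xi^3.\]
Lemma~\ref{lem:plant} gives $\E[P+\Gamma(X)]\ge\REV_M(\tilde D)-O(\xi^3)$. So~\eqref{eq:LP} is at least $\OPT-O(\xi)$.

It remains to enforce $X_j\ge\xi^4$. Replace each $X_j$ and each $\alpha_j$ by its image under $y\mapsto(1-\xi^4)y+\xi^4$, and replace $P$ by $(1-\xi^4)P$. Every utility of $w$ is multiplied by $1-\xi^4$ and then increased by $\xi^4\|w\|_1$, so the rule stays truthful. The objective keeps at least a $1-\xi^4$ fraction of its value, and $\xi^4\,\OPT=O(\xi^3)$.
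\end{proof}

\subsection{Step 4: The Menu}

Let $S_X$ be the random set that contains each bundle $B_j$ independently with probability $X_j$.

\begin{lemma}\label{lem:value}
Let $\mathsf{err}:=\sup_{X\in[\xi^4,1]^m}|\tilde v(S_X)-w\cdot X-\Gamma(X)|$. Then $\E[\mathsf{err}]=O(\xi^3)$.
\end{lemma}

\begin{proof}
Fix $X$ and a realization $S$ of $S_X$. The vector $\tilde b$ has at most $m\le k$ nonzero coordinates. Making room for them among the $k$ items that the buyer uses displaces at most $m\delta$ of dust. With~\eqref{eq:model}, this gives
\[\Big|\tilde v(S)-\sum_{j:B_j\subseteq S}w_j-r(S)\Big|\le1/T+m\delta\le2/T .\]
The sum over $j$ has mean $w\cdot X$ over $S$, so it remains to compare $r(S)$ with $\Gamma(X)$.

By Lemma~\ref{lem:basic}(a), $r(S)$ is the minimum of the convex function $h_S(\theta):=k\theta+\sum_{i\in S}(r_i-\theta)^+$ on $[0,\infty)$. On the grid, $|h_S-\bar h_X|\le\zeta:=\zeta'+\zeta''$, where
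\[\zeta':=\sum_{\theta\in\Theta}\sum_j\Big|\sum_{i\in B_j}(r_i-\theta)^+-\mu(B_j,\theta)\Big|,\qquad
\zeta'':=\sum_{\theta\in\Theta}\Big|\sum_j\big(\I(B_j\subseteq S)-X_j\big)\mu(B_j,\theta)\Big| .\]
Here $\zeta'$ does not depend on $X$ or $S$. Its inner sums have variance at most $\delta\mu(B_j,\theta)$, so Cauchy--Schwarz gives $\E[\zeta']\le|\Theta|\sqrt{m\delta U_1}=O(\xi^3)$. Likewise, for every $X$, \eqref{eq:params} gives $\E_S[\zeta'']\le|\Theta|\sqrt{2\eta U_1}=O(\xi^3)$.

It now suffices to prove that $\Gamma(X)-\zeta-\xi^3\le r(S)\le\Gamma(X)+\zeta$. The upper bound is immediate. For the lower bound, let $\theta^*$ minimize $h_S$.
\begin{itemize}
\item If $\theta_0\le\theta^*\le\max\Theta$, round $\theta^*$ up to the grid. This increases $h_S$ by at most $\xi^3$.
\item If $\theta^*>\max\Theta$, then $r(S)\ge k\theta^*\ge4U\ge\Gamma(X)$.
\item If $\theta^*<\theta_0$, then $\theta_0>0$, so $\bar h_X(\theta_0)\ge\xi^4U_1=12U$. By convexity, $h_S(\theta_0)\le h_S(\theta_1')$. Since $\bar h_X(\theta_1')\le4U$, this forces $\zeta\ge4U\ge\Gamma(X)$, and the bound follows from $r(S)\ge0$.\qedhere
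\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Take an optimal solution $(X,P,\alpha)$ of the program. For each $w'$, offer $S_{X(w')}$ at the price $P(w')+\Gamma(X(w'))$. Then $a_i\le\alpha_j$ for $i\in B_j$.

The utility of $\tilde v(w,Z)$ for option $w'$ is within $\mathsf{err}$ of $w\cdot X(w')-P(w')$. So option $w$ has regret at most $2\,\mathsf{err}$. Lemmas~\ref{lem:value} and~\ref{lem:nudge} give objective at least $\Phi-O(\xi)$ on $\tilde D$, and Lemma~\ref{lem:close} gives the same on $D$. Together with Lemma~\ref{lem:largeLP}, this shows that the twice-discounted menu and $\Phi$ are a solution.

The number of options is at most $(|\mathcal L|+1)^m$. Since $m\le1/\Delta_*$, this is $\exp\exp\exp(O(\xi^{-5}))$, and the number of variables and constraints in the program has the same form. The interval $(\delta,\Delta]$, the number $\theta_0$, the profiles and the bundles are computed directly from the marginals. The buyer evaluates an option by enumerating the $2^m$ unions of bundles.
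\end{proof}

\section{Outline and Proofs: The Leading Term of the Menu Complexity}\label{sec:sharp}

Let $\mc(n,k,\eps)$ be the least $c$ such that every $k$-demand distribution over $n$ independent items has a $(1-\eps)$-approximate menu with $\mc(M)\le c$. Define $\wsmc(n,k,\eps)$ in the same way. The lower bound below uses an observation of~\cite{HN13}: one price earns no more than the best price for the grand bundle.

\begin{theorem}\label{thm:sharp}
Fix $\eps\in(0,1)$. As $n\to\infty$, we have $\wsmc(n,k,\eps)=(1-\eps+o(1))n$, uniformly in $k$. The same formula holds for $\mc(n,1,\eps)$ and for $\mc(n,n,\eps)$.
\end{theorem}

\begin{proof}
\emph{Upper bound.} Run the proof of Theorem~\ref{thm:main} with a much smaller accuracy parameter $\eps'$, and with $\alpha=1-\eps+O(\eps')$ in Proposition~\ref{prop:reduction}. This gives a $(1-\eps)$-approximation of complexity at most $(1-\eps+O(\eps'))n+f(\eps')+1$. Let $n\to\infty$ and then $\eps'\to0$.

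\emph{Lower bound.} Let $v_i=R^i$ with probability $R^{-i}$, and $v_i=0$ otherwise. Offering each item alone at price $R^i$ earns at least $n(1-1/(R-1))$.

Given a price $p>0$, let $i$ be the least index with $\sum_{j\le i}R^j\ge p$. (If there is none, nobody pays $p$.) A buyer who pays $p$ has $v_j>0$ for some $j\ge i$. So all options of price $p$ together earn at most
\[\sum_{j\le i}R^j\cdot\sum_{j\ge i}R^{-j}\le\Big(\frac R{R-1}\Big)^2 .\]
For large $R$, a $(1-\eps)$-approximation therefore uses at least $(1-\eps)n$ distinct positive prices. Each orbit has only one price.
\end{proof}

\section{A Barrier Example for a Subadditive Buyer}\label{sec:subadd}

A distribution is \emph{subadditive over independent items}~\cite{RW15} if the items have independent random attributes, the value of a set depends only on the attributes of its items, and every resulting valuation is monotone and subadditive. We show that Theorem~\ref{thm:main} fails for this class. The proof counts descriptions of menus, in the spirit of~\cite{CTT19} and~\cite[Section~7.1]{KMSSW19}.

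\begin{theorem}\label{thm:subadd}
For $n=3m$, there is a distribution $D$ that is subadditive over $n$ independent items such that every menu $M$ with $\REV_M(D)\ge0.99\,\REV(D)$ has $\wsmc(M)\ge2^m/\poly(m)$.
\end{theorem}

\begin{proof}
There are $m$ address items, whose attributes are independent uniform bits $z_1,\dots,z_m$. There are $2m$ further items $(j,0)$ and $(j,1)$, for $j\in[m]$, with constant attributes. Let $S_z$ consist of all address items and the items $(j,z_j)$. For $h:\{0,1\}^m\to\{0,1\}$, define
\[v^h_z(S):=\I(S\ne\emptyset)+\frac{1+h(z)}2\,\I(S\supseteq S_z).\]
This valuation is monotone. It is subadditive because nonempty sets have values in $[1,2]$. The value of $S$ depends on $z$ only if $S$ contains all address items. Offering each $S_z$ at price $(3+h(z))/2$ extracts the entire surplus, so this menu is optimal and earns at most $2$.

Let $M$ earn a $0.99$ fraction of the optimum. Call $z$ \emph{good} if it pays at least $(3+h(z))/2-0.1$. By Markov's inequality, at least $80\%$ of all $z$ are good. Let $v_z^+$ be the valuation above with $h(z)$ replaced by $1$. It does not depend on $h$. Put $u^+(z):=u_M(v_z^+)$.
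\begin{itemize}
\item If $z$ is good and $h(z)=1$, then $u^+(z)\le0.1$.
\item If $z$ is good and $h(z)=0$, then $z$ buys an option costing at least $1.4$. Its allocation must contain $S_z$ with probability at least $0.8$, so $u^+(z)\ge0.4$.
\end{itemize}
Thus knowing $u^+$ to within $0.1$ determines $h$ on the good $z$.

We can encode $u^+$ to this accuracy with $\poly(n)$ bits per orbit. Ignore orbits priced above $2$. For each other orbit, record at most $\log_2n!$ generators of its group, and its price to within $0.05$. Replace its representative $S$ by the uniform distribution on $O(n\log n)$ sampled sets. By Hoeffding's inequality and a union bound, some sample preserves $v_z^+(\sigma(S))$ to within $0.05$ for all $2^mn!$ pairs $(z,\sigma)$.

So a string of $\wsmc(M)\cdot\poly(n)$ bits describes a function that agrees with $h$ on $80\%$ of the inputs. Any one function does so for at most $2^{0.73\cdot2^m}$ of the $2^{2^m}$ choices of $h$. Hence some $h$ requires $\Omega(2^m)$ bits.
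\end{proof}

\appendix
\section{Distributions Given by Sample Access}\label{app:samples}

In the input model of~\cite{KMSSW19}, one can sample from $D$. One can also obtain $\rho_i(y)$, together with a price $p\ge y$ that achieves a $1-\eps$ fraction of it. In this model Theorem~\ref{thm:main} holds with a randomized algorithm that uses $f(\eps)\poly(n)$ time and oracle calls, and succeeds with probability at least $2/3$. Two changes are needed.

First, when fixing the scale, estimate $\E[V(v\wedge R)]$ to within $R$ from $\poly(n)$ samples. Accept the second inequality of Lemma~\ref{lem:scale} if the estimate is at most $9R$. With high probability the search still stops at some $R\le8\REV(D)$, and~\eqref{eq:tails} holds.

Second, sample each $D^t$ by rejection and round the values down to multiples of $1/(nT)$. With high probability, $\poly(n,T)$ samples give empirical marginals within total variation distance $1/(nT^2)$ of the rounded marginals. Their product can be coupled to $D^t$ with $\E\|v-\tilde v\|_1\le2/T$. It therefore forms an explicit core instance that is close to $D^t$. By Lemma~\ref{lem:close}, a solution for it becomes a solution for $D^t$ after discounting. The weights $\beta_i$ and the prices $p_i$ come from the oracle.

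\end{document}
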